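\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\al}{\alpha}\newcommand{\lda}{\lambda}\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}\newcommand{\va}{\varepsilon}\newcommand{\ba}{\bar\varepsilon}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\sD}{\mathscr{D}}\newcommand{\sB}{\mathscr{B}}\newcommand{\er}{\mathfrak{e}}
\newcommand{\sA}{\mathsf{A}}\newcommand{\sbb}{\mathsf{B}}\newcommand{\sx}{\mathsf{x}}
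\newcommand{\sd}{\mathsf{d}}\newcommand{\sT}{\mathsf{T}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\ddt}{\frac{d}{dt}}

\begin{document}

\title{\textbf{Extinction profiles for the Sobolev critical fast diffusion equation in bounded domains: arbitrary energy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the extinction of every nonnegative solution of the Sobolev critical fast diffusion equation in a smooth bounded domain with zero Dirichlet data. No bound on the energy and no further condition on the domain are imposed. The rescaled solution converges in relative error either to a steady state, or to a sum of finitely many bubbles of comparable heights whose centers converge to distinct interior points. The speed of concentration is governed by the least eigenvalue of a matrix of Green's functions. Besides the known speed there is a slower one, which occurs in every domain.
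\end{abstract}

\section{Introduction}

Let $\om\subset\R^n$, $n\ge3$, be a smooth bounded domain, and put $m=\frac{n-2}{n+2}$, $p=\frac1m$ and $d(x)=\operatorname{dist}(x,\pa\om)$. We study the problem
\be\label{fde}
\pa_\tau\rho=\Delta\rho^m\ \text{ in }\om\times(0,\infty),\qquad \rho=0\ \text{ on }\pa\om\times(0,\infty),\qquad \rho(\cdot,0)=\rho_0,
\ee
where $\rho_0\in C^1(\overline\om)$ is nonnegative, nontrivial and zero on $\pa\om$. The solution vanishes at a finite time $T^*$. On compact subintervals of $(0,T^*)$, the function $\rho^m$ is comparable to $d$ \cite{DKV}, and all its time derivatives are $C^2$ up to the boundary \cite{JX19,JX22}. The extinction is described by
\be\label{resc}
v(x,t)=\Big(\frac{n+2}{4(T^*-\tau)}\Big)^{\frac{n-2}4}\rho^m(x,\tau),\qquad t=\frac{n+2}4\ln\frac{T^*}{T^*-\tau},
\ee
which solves
\be\label{flow}
\pa_tv^p=\Delta v+v^p\ \text{ in }\om,\qquad v=0\ \text{ on }\pa\om .
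\ee
The steady states are the solutions of
\be\label{ell}
-\Delta S=S^p,\quad S>0\ \text{ in }\om,\qquad S=0\ \text{ on }\pa\om.
\ee

For subcritical $p$, the rescaled solution always tends to a steady state; see Berryman-Holland \cite{BH}, Feireisl-Simondon \cite{FS}, Bonforte-Grillo-V\'azquez \cite{BGV} and Bonforte-Figalli \cite{BF}. At the critical exponent, \eqref{ell} has no solution in star-shaped domains, and $v$ may concentrate in the form of the bubbles
\[
U_{a,\lda}(x)=c_n\Big(\frac{\lda}{1+\lda^2|x-a|^2}\Big)^{\frac{n-2}2},\qquad c_n=[n(n-2)]^{\frac{n-2}4}.
\]
We write $U=U_{0,1}$, and $PU_{a,\lda}$ for the function in $H^1_0(\om)$ with $-\Delta PU_{a,\lda}=U_{a,\lda}^p$. Let $Y_\om(u)=\|\nabla u\|_{L^2}^2/\|u\|_{L^{p+1}}^2$, and let $K(n)$ be its infimum on $H_0^1(\om)$.

Galaktionov-King \cite{GK} found the extinction rate of radial solutions in a ball. Sire-Wei-Zheng \cite{SWZ} constructed solutions with finitely many bubbles and $\lda\sim t^{1/(n-2)}$. They also conjectured that bubble towers exist (see the introduction of \cite{JX20}). Jin-Xiong \cite{JX20} obtained a bubble decomposition along sequences of times. In \cite{JX24}, the starting point of this paper, they proved that if
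\be\label{thr}
Y_\om(\rho_0^m)\le2^{2/n}K(n),
\ee
then $v$ converges in relative error either to a steady state, or to one bubble with convergent center and $\lda\sim t^{1/(n-2)}$. We remove the assumption \eqref{thr}.

Let $G(x,y)=|x-y|^{2-n}-H(x,y)$ be the Dirichlet Green's function, and let $\om^{(k)}$ be the set of $k$-tuples of distinct points of $\om$. As in Bahri-Li-Rey \cite{BLR}, for $a\in\om^{(k)}$ define the matrix $M(a)$ by
\[
M_{ii}=H(a_i,a_i),\qquad M_{ij}=-G(a_i,a_j)\quad(i\ne j).
\]
By the Perron-Frobenius theorem its least eigenvalue $\mu(a)$ is simple and has a unit eigenvector $\zeta(a)$ with positive entries. Both are smooth in $a$.

\begin{thm}\label{main}
Let $\rho$ solve \eqref{fde} and let $v$ be given by \eqref{resc}. There are positive constants $C,\gamma,t_0$, depending on $n,\om,\rho_0$, such that exactly one of the following holds.
\begin{itemize}
\item[(i)] There is a solution $S$ of \eqref{ell} such that $\|v(\cdot,t)/S-1\|_{C^2(\overline\om)}\le Ct^{-\gamma}$ for $t\ge t_0$.
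\item[(ii)] There are an integer $k\ge1$ and smooth functions $a(t)\in\om^{(k)}$ and $\lda_i(t)\ge t^\gamma$ such that
\[
\left\|\frac{v(\cdot,t)}{\sum_{i=1}^kPU_{a_i(t),\lda_i(t)}}-1\right\|_{L^\infty(\om)}\le Ct^{-\gamma}\qquad\text{for }t\ge t_0 .
\]
Moreover, $a(t)$ converges to some $a^\infty\in\om^{(k)}$ with $\mu(a^\infty)\ge0$, every quotient $\lda_i/\lda_j$ has a finite positive limit, and $k^{2/n}K(n)<Y_\om(\rho_0^m)$.
\end{itemize}
\end{thm}

In particular, nonnegative solutions form no bubble towers and no clusters, and a bubble never sits on a nontrivial steady state. To state the speed of concentration, put
\[
A=\frac{(n-2)(n+1)}{n+2}\cdot\frac{\int_{\R^n}(1+|y|^2)^{-\frac{n+2}2}\,dy}{\int_{\R^n}(1+|y|^2)^{-n}\,dy}.
\]

\begin{thm}\label{rates}
Assume alternative (ii), and evaluate $M,\mu,\nabla\mu,\zeta$ at $a^\infty$.
\begin{itemize}
\item[(a)] If $\mu>0$, then $|a(t)-a^\infty|=O(t^{-\frac2{n-2}})$ and $t^{-\frac1{n-2}}\lda_i(t)\to(2A/b_i^2)^{\frac1{n-2}}$, where $b\in(0,\infty)^k$ is the unique solution of $b_i(Mb)_i=1$, $1\le i\le k$.
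\item[(b)] If $\mu=0$ and $\nabla\mu\ne0$, then $t^{\frac1{n-1}}(a(t)-a^\infty)$ has a nonzero limit, and
\[
t^{-\frac1{n-1}}\lda_i(t)\to\zeta_i^{-\frac2{n-2}}B^{\frac1{n-1}},\qquad B=\frac{2(n-1)A}{(n-2)^{3/2}\sqrt k}\Big(\sum_j\zeta_j^{\frac4{n-2}}|\nabla_{a_j}\mu|^2\Big)^{1/2}.
\]
\item[(c)] If $\mu=0$ and $\nabla\mu=0$, then $\lda_i(t)=o(t^{\frac1{n-1}})$.
\end{itemize}
If $\om$ is star-shaped, then every solution satisfies (ii) with (a) or (b).
\end{thm}

\begin{thm}\label{exist}
For every $\om$, every $k\ge2$ and every $\eta_0>0$, there is $\rho_0$ with $Y_\om(\rho_0^m)<k^{2/n}K(n)+\eta_0$ whose solution has $k$ bubbles and satisfies (b).
\end{thm}

Under \eqref{thr} we have $k=1$ and $\mu=H(a,a)>0$, which gives back the theorem of \cite{JX24}. Theorem \ref{exist} shows that the rate found there fails immediately above the threshold \eqref{thr}. Indeed, in the original variables,
\[
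\|\rho(\cdot,\tau)\|_{L^\infty}\sim(T^*-\tau)^{\frac{n+2}4}|\ln(T^*-\tau)|^{\varkappa},
\]
with $\varkappa=\frac{n+2}{2(n-2)}$ in case (a) and $\varkappa=\frac{n+2}{2(n-1)}$ in case (b). In case (c) we do not determine the exact rate, and we do not know whether this case occurs. Theorem \ref{main} does cover it.

The matrix $M$ also governs the bubbling solutions of the critical heat equation built by Cort\'azar-del Pino-Musso \cite{CdM}. For that equation in $\R^n$, $n\ge7$, Kim-Merle \cite{KM} classified several multi-bubble regimes under a non-collision hypothesis. They discovered a new rate at degenerate configurations, and case (b) is its analogue here.

The proof of Theorem \ref{main} has three parts. First, a comparison with Kelvin transforms gives a Harnack inequality over time intervals. This adapts the reflection method of Ye \cite{Ye} and the moving spheres proof of Schoen's inequality in \cite{LZ}. It yields a sequence of times with only bubbles, all of comparable heights. Second, the energy is never below its limit. This keeps the bubbles apart, and together with the equations for the parameters it keeps their heights comparable for all later times. Third, we prove a \L ojasiewicz inequality which forces the centers to converge.

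Inequalities of this kind near bubbles were obtained by Malchiodi-Rupflin-Sharp \cite{MRS} for the $H$-functional, and recently by Jin-Xiong-Zhou \cite{JXZ} for $Y_\om$. We do not use those results, and prove directly the form that we need. The difficulty is that the reduced energy need not be analytic at $\lda=\infty$. We show that it lies in a quasianalytic class of the type used by Ilyashenko \cite{Il} for limit cycles.

Section \ref{s2} contains known facts and the Harnack inequality. Section \ref{s3} gives estimates near a sum of bubbles, and Section \ref{s4} the decomposition for all large times. The \L ojasiewicz inequality is proved in Section \ref{s5}. Theorems \ref{main} and \ref{rates} are proved in Section \ref{s6}, and Theorem \ref{exist} in Section \ref{s7}.

\section{Preliminaries}\label{s2}

The norms of $H_0^1(\om)$, $H^{-1}(\om)$ and $L^s(\om)$ are denoted by $\|\cdot\|$, $\|\cdot\|_*$ and $\|\cdot\|_s$. Let
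\[
J(u)=\frac12\int_\om|\nabla u|^2-\frac1{p+1}\int_\om u_+^{p+1},\qquad J_0=\frac1n\int_{\R^n}U^{p+1}=\frac1nK(n)^{n/2}.
\]
For a solution of \eqref{flow}, put $\cR=-v^{-p}\Delta v=1-pv_t/v$ and $D^2=\int_\om(\cR-1)^2v^{p+1}$. We have $\pa_tv^p=-J'(v)=(1-\cR)v^p$ and $\|\pa_tv^{\frac{p+1}2}\|_2\le D$. Hence, for $s<t$,
\be\label{basic}
\ddt J(v)=-\frac1pD^2,\qquad\|J'(v)\|_*\le C\|v\|_{p+1}^{\frac2{n-2}}D,\qquad\|v(t)-v(s)\|_{p+1}^{\frac{p+1}2}\le\int_s^tD .
\ee

We quote the following from \cite{JX20} and \cite[Section 2 and Propositions 3.2--3.4]{JX24}. None of it uses \eqref{thr}.

\begin{prop}\label{known}
Let $v$ be given by \eqref{resc}.
\begin{itemize}
\item[(i)] $C^{-1}\le\|v(t)\|_{p+1}\le C$, $J(v(t))$ decreases to some $J_\infty>0$, and $\|\cR-1\|_\infty\to0$.
\item[(ii)] There is $\delta_0>0$ such that $v\le Cd$ on $\{d<\delta_0\}\times[1,\infty)$.
\item[(iii)] Every sequence $t_\nu\to\infty$ has a subsequence along which
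\[
\Big\|v(t_\nu)-v_\infty-\sum_{i=1}^kPU_{a_{i,\nu},\lda_{i,\nu}}\Big\|\to0,\qquad J_\infty=J(v_\infty)+kJ_0 .
\]
Here $k\ge0$, $v_\infty$ is zero or solves \eqref{ell}, $d(a_{i,\nu})>\delta_0/2$, $\lda_{i,\nu}\to\infty$, and
$\frac{\lda_{i,\nu}}{\lda_{j,\nu}}+\frac{\lda_{j,\nu}}{\lda_{i,\nu}}+\lda_{i,\nu}\lda_{j,\nu}|a_{i,\nu}-a_{j,\nu}|^2\to\infty$ for $i\ne j$.
\item[(iv)] If $v(t_\nu)$ converges in $L^{p+1}$ for some $t_\nu\to\infty$, then Theorem \ref{main}(i) holds.
\end{itemize}
\end{prop}

In \cite{JX24}, (iv) is stated for $v/\|v\|_{p+1}$, in a time variable comparable to $t$. The rate passes to $v$ through the identity $\|v(t)\|_{p+1}^{p-1}=\frac4{n+2}\int_0^\infty e^{-\frac{4s}{n+2}}Y_\om(v(t+s))\,ds$ from the proof of Theorem 1.1 there.

By (i), $D\to0$ and $D\in L^2(1,\infty)$. Differentiating \eqref{flow} in $t$ and testing with $v_t$ gives
\[
\ddt\int v^{p-1}v_t^2=-\frac2p\int|\nabla v_t|^2+\int\Big(2-(p-1)\frac{v_t}v\Big)v^{p-1}v_t^2 .
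\]
Since $v_t/v$ is bounded for $t\ge1$, it follows that
\be\label{Dgrowth}
\ddt D^2\le CD^2\qquad\text{for }t\ge1.
\ee

\begin{lem}\label{harnack}
Let $\underline v(t)=\min\{v(x,t):d(x)\ge\delta_0/2\}$. There is $C$ such that
\[
\max_{\overline\om\times[1,T]}v\cdot\min_{[1,T]}\underline v\le C\qquad\text{for all }T\ge1.
\]
\end{lem}

\begin{proof}
Suppose that for some $T_\nu$ the maximum $h_\nu=v(x_\nu,t_\nu)$ and the minimum $m_\nu$ satisfy $h_\nu m_\nu\to\infty$. Since $m_\nu\le\underline v(1)$, we have $h_\nu\to\infty$. Thus $t_\nu\to\infty$ and $d(x_\nu)\ge\delta_0$. Take $x_\nu$ as the origin, let $R^2=2n(n-2)$ and $r_\nu=Rh_\nu^{-2/(n-2)}$, and set
\[
v^*(x,t)=\Big(\frac{r_\nu}{|x|}\Big)^{n-2}v\Big(\frac{r_\nu^2x}{|x|^2},t\Big),\qquad r_\nu\le|x|\le\delta_0/2,\quad1\le t\le T_\nu .
\]
By conformal invariance $v^*$ solves the differential equation in \eqref{flow}. We compare it with $v$ on the parabolic boundary, for large $\nu$.

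On $|x|=r_\nu$ the two functions agree. On $|x|=\delta_0/2$ we have $v^*\le C/h_\nu\le m_\nu\le v$. At $t=1$, there is $r_0>0$ independent of $\nu$ such that $r^{\frac{n-2}2}v(r\omega,1)$ increases for $0<r\le r_0$ and $|\omega|=1$. This gives $v^*\le v$ for $|x|\le r_0$. For $|x|\ge r_0$ we have $v^*\le Cr_\nu^{n-2}\le\underline v(1)\le v$.

Both functions are positive classical solutions, so $v^*\le v$ throughout by comparison. Since $\cR\to1$, the functions $h_\nu^{-1}v(h_\nu^{-2/(n-2)}y,t_\nu)$ subconverge locally uniformly to a solution of $-\Delta W=W^p$ in $\R^n$ with $W(0)=\max W=1$. By \cite{CGS}, $W=(1+\frac{|y|^2}{n(n-2)})^{-\frac{n-2}2}$. In the limit, $(R/|y|)^{n-2}W(R^2y/|y|^2)\le W(y)$ for $|y|\ge R$. Letting $|y|\to\infty$ gives $R^2\le n(n-2)$, a contradiction.
\end{proof}

\section{Estimates near a sum of bubbles}\label{s3}

Fix $k\ge1$ and $\Lambda\ge1$. For $\theta=(a_i,\lda_i)_{i\le k}$ write $U_i=U_{a_i,\lda_i}$, $V=V_\theta=\sum_iPU_i$, and
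\[
\xi_i=\lda_i^{-\frac{n-2}2},\qquad\va=|\xi|^{\frac2{n-2}},\qquad\ell=\min\{1,|a_i-a_j|:i\ne j\},\qquad q=\va/\ell .
\]
We call $\theta$ \emph{admissible} if $d(a_i)\ge1/\Lambda$, $\xi_i\le\Lambda\xi_j$ and $q\le\eta$, where $\eta$ is small in terms of $n,\om,k,\Lambda$. We call it \emph{separated} if also $\ell\ge1/\Lambda$. Constants in this section depend on $n,\om,k,\Lambda$.

Distances between parameters are measured in the metric $\sum_i(\lda_i^2|da_i|^2+\lda_i^{-2}d\lda_i^2)$. It has the orthonormal frame $\pa_{i0}=\lda_i\pa_{\lda_i}$, $\pa_{il}=\lda_i^{-1}\pa_{a_i^l}$, $1\le l\le n$. Put $Z_{il}=\pa_{il}U_i$ and $PZ_{il}=\pa_{il}V$, and let $Z_0,\dots,Z_n$ be the corresponding functions for $U$. By the maximum principle,
\be\label{PZ}
|PZ_{il}|+|\pa_{jl'}PZ_{il}|\le CPU_i,\qquad|PZ_{il}-Z_{il}|\le C|\xi| .
\ee
Finally, with $c_*=c_n\int_{\R^n}U^p$, let
\[
Q=\frac{c_*}2\,\xi\cdot M(a)\xi,\qquad\sigma=\ell^{n-2}\frac{|M(a)\xi|}{|\xi|}\le C,\qquad\delta=q^{\frac{n-1}2}(q^{1/2}+\sigma).
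\]

\subsection{Expansion of the energy}

The leading terms below are classical \cite{Ba,Rey,BLR}. We need remainders that improve when $\sigma$ is small.

\begin{lem}\label{expand}
For admissible $\theta$,
\begin{gather*}
\|J'(V)\|_*\le C\delta,\qquad J(V)=kJ_0+Q+O(q^{n-1}),\qquad\langle J'(V),PZ_{il}\rangle=\pa_{il}Q+O(q^{\frac{n-1}2}\delta),\\
\|V^{p-1}PZ_{il}-U_i^{p-1}Z_{il}\|_{\frac{2n}{n+2}}\le Cq^{\frac{n-1}2}.
\end{gather*}
\end{lem}

\begin{proof}
Let $B_i=B_{\ell/(4\Lambda)}(a_i)$, and write $V=U_i+\phi_i$ in $B_i$, where $V$ is comparable to $U_i$. The maximum principle gives $PU_j=U_j-c_n\xi_jH(a_j,\cdot)+O(|\xi|\va^2)$. Hence
\[
\phi_i=c_ng_i+O(|\xi|\ell^{2-n}q^2),\qquad g_i=-\xi_iH(a_i,\cdot)+\sum_{j\ne i}\xi_jG(a_j,\cdot).
\]
The function $g_i$ is harmonic in $B_i$, with $g_i(a_i)=-(M\xi)_i$ and $c_*\xi_i\nabla g_i(a_i)=-\nabla_{a_i}Q$. So $|\phi_i|\le C|\xi|\ell^{2-n}(\sigma+q+|x-a_i|/\ell)\le CU_i$. In the variable $y=\lda_i(x-a_i)$, $|y|\le C/q$, the rescaled $U_i^{p-1}|\phi_i|$ is at most $Cq^{n-2}\langle y\rangle^{-4}(\sigma+q\langle y\rangle)$. Integrating,
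\begin{align}
\|U_i^{p-1}\phi_i\|_{L^{\frac{2n}{n+2}}(B_i)}&\le C\big(q^{n-2}\sigma+q^{n-1}+q^{\frac{n+2}2}|\ln q|\big)\le C\delta,\label{e1}\\
|\xi|\ell^{2-n}\int_{B_i}U_i^{p-1}|\phi_i|&\le C\big(q^{2n-4}\sigma+q^n|\ln q|\big)\le Cq^{\frac{n-1}2}\delta.\label{e2}
\end{align}
Also $\int_{\om\setminus B_j}U_j^{p+1}+\int_{B_i}U_j^pU_i\le Cq^n$ for $i\ne j$.

Now $J'(V)=\sum_jU_j^p-V^p$. This is $O(\sum_jU_j^p)$ outside the balls, while in $B_i$
\[
J'(V)=-pU_i^{p-1}\phi_i+O\Big(U_i^{p-2}\phi_i^2+\sum_{j\ne i}U_j^p\Big).
\]
So the first estimate follows from \eqref{e1}. The last one follows from \eqref{PZ} and the computation \eqref{e1} with $\sigma$ replaced by $1$, since in each $B_j$ the difference is $O(U_j^{p-1}|\xi|\ell^{2-n})$.

Expanding $J(V)=\frac12\sum_j\int U_j^pV-\frac1{p+1}\int V^{p+1}$ in each ball, and using \eqref{PZ} and \eqref{e2}, we get
\[
J(V)=kJ_0-\frac{c_n}2\sum_i\int_{B_i}U_i^pg_i,\qquad\langle J'(V),PZ_{il}\rangle=-pc_n\int_{B_i}U_i^{p-1}Z_{il}\,g_i,
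\]
both up to $O(q^{\frac{n-1}2}\delta)$. As $g_i$ is harmonic, these integrals only involve $g_i(a_i)$ and $\nabla g_i(a_i)$. Over $\R^n$ we have $c_n\int U_i^p=c_*\xi_i$, and
\[
pc_n\int U_i^{p-1}Z_{i0}=-\frac{n-2}2c_*\xi_i,\qquad pc_n\int U_i^{p-1}Z_{il}\,(x-a_i)^l=\frac{c_*\xi_i}{\lda_i}\quad(l\ge1).
\]
The tails outside $B_i$ contribute $O(q^n)$. This proves the other two formulas.
\end{proof}

\begin{lem}\label{linear}
Let $\chi_0,\dots,\chi_n\in L^{\frac{2n}{n+2}}(\R^n)$ be such that the matrix $(\int\chi_lZ_{l'})$ is invertible, and put $\chi_{il}=\lda_i^{\frac{n+2}2}\chi_l(\lda_i(\cdot-a_i))$. If $\eta$ is small, then for all $w\in H_0^1(\om)$ and $c=(c_{il})$,
\begin{align}
\|w\|+|c|&\le C\Big\|J''(V)w-\sum c_{il}\chi_{il}\Big\|_*+C\sum\Big|\int\chi_{il}w\Big|,\label{inv}\\
\|w\|^2&\le C\langle J''(V)w,w\rangle+C\sum\Big(\int U_i^pw\Big)^2+C\sum\Big(\int U_i^{p-1}Z_{il}w\Big)^2.\label{coer}
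\end{align}
\end{lem}

\begin{proof}
Recall from \cite{Rey} that the first two eigenvalues of $-U^{1-p}\Delta$ on $\dot H^1(\R^n)$ are $1$ and $p$, with eigenspaces spanned by $U$ and by $Z_0,\dots,Z_n$. Suppose an estimate fails along a sequence with $q\to0$ and left side equal to one. Let $w_i$ be the weak limit of $w$ rescaled at the $i$-th bubble. Then $\int V^{p-1}w^2\to\sum\int U^{p-1}w_i^2$ and $\sum\|\nabla w_i\|_2^2\le\liminf\|w\|^2$.

For \eqref{inv}, we get $-\Delta w_i-pU^{p-1}w_i=\sum_lc_{il}\chi_l$ and $\int\chi_lw_i=0$. Testing with the $Z_l$ gives $c=0$, and then $w_i=0$. Hence $\|w\|^2=p\int V^{p-1}w^2+o(1)\to0$, a contradiction. For \eqref{coer}, each $w_i$ is orthogonal to both eigenspaces, so $\liminf\langle J''(V)w,w\rangle>0$, again a contradiction.
\end{proof}

\subsection{Finite dimensional reduction}

By a \emph{decomposition} of a function $u\ge0$ we mean $u=V_\theta+w$ with $\theta$ admissible, $\|w\|_{p+1}\le\eta$, and
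\be\label{orth}
\int_\om(u^p-V_\theta^p)PZ_{il}=0\qquad\text{for all }i,l .
\ee
By stereographic projection, $p\int U^{p-1}Z_lZ_{l'}=\kappa\delta_{ll'}$ with $\kappa=\frac{n^2-4}{4(n+1)}\int U^{p+1}$. By Lemma \ref{expand} and \eqref{PZ}, the derivative of the left side of \eqref{orth} in $\theta$ is
\be\label{matrix}
-\kappa\,\mathrm{Id}+O\big(q^{\frac{n-1}2}+\|w\|_{p+1}\big).
\ee
Suppose that $u$ is close to some $V_{\theta_0}$ in $L^{p+1}$. The implicit function theorem then gives a decomposition with $\theta$ at distance $O(\|u-V_{\theta_0}\|_{p+1})$ from $\theta_0$, after enlarging $\Lambda$ and $\eta$ by fixed factors. It is unique up to the order of the bubbles, and $\theta$ depends smoothly on $u^p$.

\begin{prop}\label{mod}
Let a positive solution of \eqref{flow} have a decomposition $v=V_{\theta(t)}+w$ on a time interval. Then
\be\label{west}
\|w\|\le C(D+\delta),\qquad|J(v)-J(V)|\le C(D^2+\delta^2),\qquad|\dot\theta|\le CD .
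\ee
With $\er=D^2+q^{\frac{n-1}2}(D+\delta)\le C(D^2+q^{n-1})$, we have
\be\label{ode}
\frac{\dot\xi_i}{\xi_i}=-A\xi_i(M\xi)_i+O(\er),\qquad
\dot a_i=-\frac{2A}{(n-2)^2}\lda_i^{-2}\,\xi\cdot(\nabla_{a_i}M)\xi+O(\va\er).
\ee
\end{prop}

\begin{proof}
Let $\mathsf N=v^p-V^p-pV^{p-1}w$, so that $J'(v)=J'(V)+J''(V)w-\mathsf N$. We have $\|\mathsf N\|_*\le C\|w\|_{p+1}^{\min(p,2)}$. Also $|\mathsf N|\le CV^{p-2}w^2$, with the extra term $C|w|^p$ when $p>2$. Thus $\int|\mathsf N|V\le C\|w\|_{p+1}^2$.

By \eqref{orth} and Lemma \ref{expand}, $|\int U_i^{p-1}Z_{il}w|\le C\eta\|w\|$. Now \eqref{inv}, with $\chi_l=U^{p-1}Z_l$ and $c=0$, gives the bound for $\|w\|$. Taylor's formula gives the bound for $J(v)-J(V)$.

Let $\dot\theta_{il}$ be the components of $\dot\theta$ in the frame $\pa_{il}$. Differentiating \eqref{orth} and using \eqref{matrix},
\[
\kappa\dot\theta_{il}+O\big((q^{\frac{n-1}2}+\|w\|_{p+1})|\dot\theta|\big)=-\langle J'(v),PZ_{il}\rangle .
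\]
Hence $|\dot\theta|\le CD$. Since $J''(V)PZ_{il}=p(U_i^{p-1}Z_{il}-V^{p-1}PZ_{il})$, Lemma \ref{expand} gives
\[
\langle J'(v),PZ_{il}\rangle=\pa_{il}Q+O\big(q^{\frac{n-1}2}(\delta+\|w\|)+\|w\|^2\big).
\]
So $\kappa\dot\theta_{il}=-\pa_{il}Q+O(\er)$. This is \eqref{ode}, because $A=(n-2)^2c_*/(4\kappa)$.
\end{proof}

\section{The decomposition for all large times}\label{s4}

In this section $v$ is given by \eqref{resc}, and we assume that alternative (i) fails. By Proposition \ref{known}(iv),
\be\label{noconv}
v(t_\nu)\text{ does not converge in }L^{p+1}\text{ for any sequence }t_\nu\to\infty .
\ee

\begin{prop}\label{global}
There are $k\ge1$, $\Lambda$ and $t_0$ such that $J_\infty=kJ_0$ and $v(t)$ has a decomposition with smooth separated parameters for all $t\ge t_0$. Moreover $\va\to0$ and $\|w\|\to0$.
\end{prop}

\begin{proof}
\emph{Step 1. A good sequence of times.} By \eqref{noconv} and Proposition \ref{known}(iii), $v$ is unbounded. Lemma \ref{harnack} then gives $\inf_{[1,\infty)}\underline v=0$. Choose $t_\nu\to\infty$ with $\underline v(t_\nu)=\min_{[1,t_\nu]}\underline v\to0$, so that
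\[
\|v(t_\nu)\|_\infty\,\underline v(t_\nu)\le C .
\]
For large $t$ we have $\cR\ge\frac12$, and Green's formula gives $\underline v\ge c\int v^pd$.

Apply Proposition \ref{known}(iii) to $t_\nu$. The last inequality forces $v_\infty=0$. At each bubble, the rescaled $v(t_\nu)$ converges weakly to $U$. Therefore $\int v^pd\ge c\max\xi_i$ and $\|v\|_\infty\ge c/\min\xi_i$. It follows that $\max\xi_i/\min\xi_i\le\Lambda_0$ along the sequence, for some $\Lambda_0$, and hence $q\to0$. Also $J_\infty=kJ_0$. Put $\E=J(v)-kJ_0$. It is positive, since otherwise $v$ would become stationary.

Let $H_0=\max H(x,x)$ and $G_0=\min G(x,y)>0$, both over $\{d\ge\delta_0/4\}$. Set
\[
\Lambda_1=\max(2\Lambda_0,2H_0/G_0),\qquad\Lambda=\max(2\Lambda_1^k,4/\delta_0).
\]
Take $\eta$ so small that Section \ref{s3} applies with $2\Lambda$ and a large multiple of $\eta$. Let $I_\nu$ be the maximal interval starting at $t_\nu$ on which the decomposition continues with
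\be\label{boot}
d(a_i)>\delta_0/4,\qquad\max\xi_i/\min\xi_i<\Lambda,\qquad q<\eta,\qquad\|w\|_{p+1}<\eta .
\ee

\emph{Step 2. If $s_j\to\infty$ and each $s_j$ lies in some $I_\nu$, then $\va(s_j)\to0$.} Otherwise, along a subsequence, $v(s_j)$ is within $\eta$ of a uniformly bounded function in $L^{p+1}$. Then no bubble appears in Proposition \ref{known}(iii). This contradicts \eqref{noconv}.

\emph{Step 3. The centers stay apart.} By Lemma \ref{expand} and \eqref{west}, there is $C_*$ with
\be\label{Eup}
0<\E\le Q+C_*(D^2+q^{n-1}).
\ee
Let $t\in I_\nu$, and let $t'\ge t$ be the first time with $C_*D^2\le\E$. On $[t,t')$ we have $-\ddt\sqrt\E\ge cD$. Hence $\int_t^{t'}D\le C\sqrt{\E(t_\nu)}$. By \eqref{basic} and \eqref{noconv}, $t'$ is finite, and $\|v(t')-v(t)\|_{p+1}\to0$ as $\nu\to\infty$.

So $v(t')$ has a decomposition whose parameters are within $C\eta$ of $\theta(t)$. For these parameters \eqref{Eup} gives $Q\ge-C_*q^{n-1}$. On the other hand $Q\le C\va^{n-2}-cq^{n-2}$, by the singularity of $G$. Thus $q\le C\va$ at time $t'$, and hence at time $t$. In other words, $\ell\ge\ell_0>0$ on $I_\nu$ for all large $\nu$.

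By Step 2 and \eqref{west}, $q$ and $\|w\|$ tend to zero uniformly on $I_\nu$ as $\nu\to\infty$. By Proposition \ref{known}(ii), $d(a_i)\ge\delta_0/2$ there. So only the second condition in \eqref{boot} can fail at the end of $I_\nu$.

\emph{Step 4. The heights stay comparable.} Let $\Psi=\sum_i\ln(\xi_i/\min_j\xi_j)$. By \eqref{ode} and \eqref{Eup},
\[
\ddt\sum_i\ln\xi_i=-A\,\xi\cdot M\xi+O(\er)\le C(D^2+\va^{n-1}).
\]
Suppose that $\max\xi_j\ge\Lambda_1\xi_i$. Then $(M\xi)_i\le H_0\xi_i-G_0\max\xi_j\le-\frac{G_0}2\max\xi_j$, and so
\[
\ddt\ln\xi_i\ge c\va^{n-2}-C(D^2+\va^{n-1}).
\]
Hence, for large $\nu$, $\dot\Psi\le CD^2$ almost everywhere on the set where $\max\xi_j/\min\xi_j\ge\Lambda_1$. Off this set, and at $t_\nu$, we have $\Psi\le k\ln\Lambda_1$. Therefore
\[
\max\xi_j/\min\xi_j\le e^\Psi\le\Lambda_1^k\exp\Big(C\int_{t_\nu}^\infty D^2\Big)\le\frac32\Lambda_1^k
\]
on $I_\nu$. Thus $I_\nu=[t_\nu,\infty)$ for large $\nu$. Steps 2 and 3 give the remaining assertions.
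\end{proof}

From now on $q$ and $\va$ are comparable.

\begin{lem}\label{Dsmall}
We have $D+\|w\|\le C\va^{\frac{n-1}2}$, $\er\le C\va^{n-1}$ and $\E\le C\va^{n-2}$. If $\sigma\to0$, then $D=o(\va^{\frac{n-1}2})$.
\end{lem}

\begin{proof}
Let $g=J(v)-J(V)$. By Lemma \ref{expand} and \eqref{west}, $|\ddt J(V)|\le C\delta D$ and $|g|\le C(D^2+\delta^2)$. So
\[
\dot g\le-\tfrac1pD^2+C\delta D\le-c|g|-cD^2+C\delta^2 .
\]
Since $|\dot\va|\le CD\va=o(\va)$, the quantities $\hat g=\va^{1-n}g$, $\hat D^2=\va^{1-n}D^2$ and $\hat\delta^2=\va^{1-n}\delta^2\le C$ satisfy the same inequality for large $t$, with a smaller $c$.

This gives $\limsup\hat g\le C\limsup\hat\delta^2$. If $\hat g(t)<-\frac{2C}c\sup_{s\ge t}\hat\delta(s)^2$ at a large time $t$, then $\hat g\to-\infty$ exponentially. That is impossible, because $g$ is bounded and $\va^{1-n}=e^{o(t)}$. Hence $\limsup|\hat g|\le C\limsup\hat\delta^2$. Integrating the differential inequality over $[t-1,t]$ and using \eqref{Dgrowth}, we obtain $\limsup\hat D^2\le C\limsup\hat\delta^2$. The lemma follows from this, Lemma \ref{expand} and \eqref{west}.
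\end{proof}

\begin{prop}\label{relative}
There is $\gamma>0$ such that $\|v/V-1\|_\infty\le C\va^\gamma$.
\end{prop}

\begin{proof}
Let $\varrho(x)=\va+\min_i|x-a_i|$. The standard bounds for $G$ give
\[
c|\xi|\varrho^{2-n}d\le V\le C|\xi|\varrho^{2-n}.
\]
Fix $x\in\om$ and a small constant $r$. For a function $u$ put $\tilde u(y)=u(x+r\varrho(x)y)/(|\xi|\varrho(x)^{2-n})$, on the part of $B_1$ that corresponds to $\om$. Then $\tilde V\le C$, and Lemma \ref{Dsmall} gives $\|\tilde w\|_{L^{p+1}}\le C\va^{1/2}$.

The $L^{p+1}$ norm of $v$ on $B_{r\varrho(x)}(x)\cap\om$ is small if $r$ is small and $t$ is large. Since $0\le-\Delta v\le2v^p$, the Brezis-Kato and Moser iterations give $\tilde v\le C\|\tilde v\|_{L^{p+1}}\le C$ on $B_{1/2}$. Thus $|\Delta\tilde v|+|\Delta\tilde V|\le C$ there, and $\tilde w$ is bounded in $C^{1,1/2}$ on $B_{1/4}$, up to the boundary of $\om$. Interpolation gives $|w|+\varrho|\nabla w|\le C\va^\gamma|\xi|\varrho^{2-n}$. As $w=0$ on $\pa\om$ and $\varrho\ge c$ near $\pa\om$, we conclude that $|w|\le C\va^\gamma|\xi|\varrho^{2-n}d\le C\va^\gamma V$.
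\end{proof}

\section{A \L ojasiewicz inequality near separated bubbles}\label{s5}

\begin{thm}\label{loj}
Given $k$ and $\Lambda$, there are $\eta,\vartheta\in(0,1)$, $N>0$, and a positive nonincreasing function $\phi\in L^1(0,\eta)$ with the following property. Let $\theta$ be separated, let $u\in H_0^1(\om)$ satisfy $\|u-V_\theta\|_{p+1}\le\eta$, and suppose that $\E=J(u)-kJ_0\in(0,\eta)$. Then
\[
\phi(\E)\|J'(u)\|_*\ge\va .
\]
If moreover $\E\le\va^N$, then $\|J'(u)\|_*\ge\E^{1-\vartheta}$.
\end{thm}

Note that $s\phi(s)\to0$ as $s\to0$ for any such $\phi$. We first prove an inequality for a class of functions of finitely many variables. Then we show that the reduced energy belongs to this class.

\subsection{Germs with a Dulac expansion}

Let $\Sigma(L_0)=\{L\in\C:\re L>L_0,\ |\im L|<(\re L)^2\}$. For a complex Banach space $\mathcal X$, let $\sD(\mathcal X)$ be the set of holomorphic maps $g:\Sigma(L_0)\to\mathcal X$, with $L_0$ depending on $g$, such that for every $N$
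\be\label{dulac}
g(L)=\sum_{j=0}^Ng_j(L)e^{-jL}+O\big(e^{-(N+\frac12)\re L}\big)\qquad\text{as }\re L\to\infty .
\ee
Here each $g_j$ is meromorphic at $L=\infty$, and $g_0$ is holomorphic there. We put $g(\infty)=g_0(\infty)$, and identify maps that agree for large $\re L$. Powers of $|L|$ are $e^{o(\re L)}$ in $\Sigma(L_0)$. The class has two properties.

\begin{itemize}
\item[(D1)] If $\Phi$ is a holomorphic map between Banach spaces, defined near $g(\infty)$, then $\Phi\circ g\in\sD$.
\item[(D2)] If $g\ne0$, then $g=e^{-jL}L^l\tilde g$ with integers $j\ge0$ and $l$, where $\tilde g\in\sD(\mathcal X)$ and $\tilde g(\infty)\ne0$.
\end{itemize}

Property (D1) follows from Taylor's formula for $\Phi$ at $g_0(L)$. For (D2) we must show that $g=0$ if all $g_j$ vanish. We recall the argument from \cite{Il}. The map $\psi(z)=L_0+z+3\sqrt{z+1}$ sends $\{\re z\ge0\}$ into $\Sigma(L_0)$, and $\re\psi\ge\re z$. For large $L_0$ and every $N$, the function $e^{Nz}g(\psi(z))$ is bounded. By the Phragm\'en-Lindel\"of principle it is bounded by $\sup\|g\|$. Letting $N\to\infty$ gives $g=0$.

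Let $\cO_{\mathbf r}$ be the Banach algebra of power series in $\sx\in\C^\sd$ that converge absolutely on the closed polydisc of polyradius $\mathbf r$.

\begin{prop}\label{finite}
Let $f\in\sD(\cO_{\mathbf r})$ be real for real $(L,\sx)$, with $f(\infty)=0$. There are $N$, $\vartheta\in(0,1)$ and a positive nonincreasing integrable $\phi$ such that, for large real $L$ and small real $\sx$,
\begin{align}
|\nabla_\sx f|&\ge|f|^{1-\vartheta}&&\text{if }|f|\le e^{-NL},\label{L1}\\
\phi(f)\big(|\nabla_\sx f|+e^L|\pa_Lf|\big)&\ge1&&\text{if }f>0.\label{L2}
\end{align}
\end{prop}

\begin{proof}
Steps 1 and 2 adapt the classical treatment of convergent power series \cite{GR} and the valuative proof of \L ojasiewicz's inequality \cite{LT}. For the commutative algebra see \cite{Eis}.

\emph{Step 1. A ring.} Let $\sB_\sd$ be the integral domain of germs $e^{jL}g(L,\sx)$ at $(\infty,0)$, where $j\ge0$ and $g\in\sD(\cO_{\mathbf r})$ for some $\mathbf r$. It is stable under $\pa/\pa\sx_i$ and under linear changes of $\sx$. By (D1) and (D2), $\K=\sB_0$ is a field.

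Let $0\ne g\in\sB_\sd$. By (D2), after multiplication by an element of $\K$, we have $g\in\sD(\cO_{\mathbf r})$ and $g(\infty)\ne0$. After a linear change of $\sx$, $g(\infty)$ has finite order $j$ on the $\sx_\sd$-axis. By the Weierstrass division theorem in Banach algebras \cite{GR}, there are arbitrarily small $\mathbf r$ for which
\[
(h,h_0,\dots,h_{j-1})\mapsto h\,g(\infty)+\sum_{l<j}h_l\sx_\sd^l
\]
is an isomorphism onto $\cO_{\mathbf r}$. Here $h\in\cO_{\mathbf r}$, and the $h_l\in\cO_{\mathbf r}$ do not depend on $\sx_\sd$. The map stays invertible when $g(\infty)$ is perturbed, and its inverse is holomorphic in the perturbation. By (D1), $\sB_\sd/g\sB_\sd$ is generated by $1,\sx_\sd,\dots,\sx_\sd^{j-1}$ as a module over $\sB_{\sd-1}$. Induction on $\sd$ now gives three facts.
\begin{itemize}
\item $\sB_\sd$ is Noetherian, since its quotient by any nonzero element is.
\item $\sB_\sd$ is a Jacobson ring. Indeed, its quotient by a nonzero prime is finite over $\sB_{\sd-1}$. The zero ideal is the intersection of the kernels of the substitutions $\sx=c/L$, $c\in\C^\sd$, which map $\sB_\sd$ onto $\K$.
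\item If $\sB_\sd/\mathfrak a$ has dimension zero, then $\K[\sx]\to\sB_\sd/\mathfrak a$ is onto. Indeed, for $\sd\ge1$ we have $\mathfrak a\ne0$. After a linear change, $\sB_\sd/\mathfrak a$ is then generated by finitely many powers of $\sx_\sd$ over $\sB_{\sd-1}/(\mathfrak a\cap\sB_{\sd-1})$, which also has dimension zero.
\end{itemize}

\emph{Step 2. Proof of \eqref{L1}.} We may assume $f\ne0$. Write $\sB=\sB_\sd$ and $f_i=\pa f/\pa\sx_i$. We claim that $f$ is a unit of the Noetherian domain $\sB'=\sB[f_1/f,\dots,f_\sd/f]$.

Otherwise $f$ lies in a maximal ideal $\mathfrak M$ of $\sB'$. Since $\sB$ is Jacobson, $\mathfrak m=\mathfrak M\cap\sB$ is maximal. The local ring $\sB'_{\mathfrak M}$ is dominated by a discrete valuation ring. In characteristic zero, its completion is $\mathbb F[[T]]$ with a coefficient field $\mathbb F\supset\K$. In this ring $0<\ord f\le\ord f_i$ for all $i$.

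Consider the derivation $g\mapsto\pa_Tg-\sum_i(\pa g/\pa\sx_i)\,\pa_T\sx_i$ from $\sB$ to $\mathbb F[[T]]$. It vanishes on $\K[\sx]$ and maps $\mathfrak m^j$ into $T^{j-1}\mathbb F[[T]]$. Since $\sB=\K[\sx]+\mathfrak m^j$ for every $j$, it is zero. Therefore
\[
\ord f-1=\ord\pa_Tf\ge\min_i\ord f_i\ge\ord f,
\]
which is absurd. The claim follows.

So $1/f$ is a polynomial in the $f_i/f$, of degree at most some $j\ge1$, with coefficients in $\sB$. These coefficients are $O(e^{N'L})$ for some $N'$. Hence, where $f\ne0$,
\[
|f|^{j-1}\le Ce^{N'L}(|f|+|\nabla_\sx f|)^j .
\]
This gives \eqref{L1} with $N=2N'+1$ and any $\vartheta<\frac1{2j}$.

\emph{Step 3. Proof of \eqref{L2}.} If $f\le e^{-NL}$, use \eqref{L1}. For the other points, let $\tilde f$ be the sum of the terms $j\le N+2$ in \eqref{dulac}. Regard it as a function of $(z,\sx)$, $z=e^{-L}$, on a small real box. It is definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DM}.

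Kurdyka's theorem \cite[Theorem 1]{Ku} concerns a positive definable $C^1$ function $\tilde f$ on a bounded open set. It provides a positive increasing definable $C^1$ function $\Psi$ such that $|\nabla(\Psi\circ\tilde f)|\ge1$ where $\tilde f$ is small. We apply it on $\{\tilde f>0\}$. Since $\Psi'$ is monotone near $0$, it is bounded by a nonincreasing integrable $\phi$. Thus $|\nabla\tilde f|\ge1/\phi(\tilde f)\ge\tilde f$.

By Cauchy's estimates, $f-\tilde f$ and its $(z,\sx)$-gradient are $O(z^{N+3/2})$. So if $f\ge z^N$, then $\tilde f\ge f/2$ and $|\nabla f|\ge\frac12|\nabla\tilde f|\ge1/(2\phi(f/2))$.
\end{proof}

\subsection{Passage through a neck}

Let $\sA$ and $\sbb$ be self-adjoint operators on two complex Hilbert spaces, with spectra in $\{0,1,2,\dots\}$ and $\{1,2,\dots\}$ respectively. Let $\cB_r=\{\max(\|X\|,\|Y\|)<r\}$. Let $F=(F_1,F_2)$ be holomorphic on $\{|z|<2\}\times\cB_{4r_0}$, with $\|F\|\le r_0/100$. For $(\al,\beta)\in\cB_{r_0}$ consider
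\be\label{neck}
\begin{aligned}
X'&=-\sA X+e^{-2s}F_1(e^{-s},X,Y),&X(0)&=\al,\\
Y'&=\sbb Y+e^{-2s}F_2(e^{-s},X,Y),&Y(L)&=\beta .
\end{aligned}
\ee
We understand it in the integral form
\[
X(s)=e^{-s\sA}\al+\int_0^se^{-(s-s')\sA}e^{-2s'}F_1\,ds',\qquad Y(s)=e^{-(L-s)\sbb}\beta-\int_s^Le^{-(s'-s)\sbb}e^{-2s'}F_2\,ds'.
\]
The contraction principle gives a unique solution in $\overline{\cB_{2r_0}}$. The same holds on $[0,\infty)$, with the term containing $\beta$ omitted. Call that solution $(X_\infty,Y_\infty)$. Define $g(L)(\al,\beta)=(X(L),Y(0))$, and let $\mathcal X$ be the Banach space of bounded holomorphic maps on $\cB_{r_0}$.

\begin{lem}\label{necklem}
The map $g$ extends to an element of $\sD(\mathcal X)$. Its value at infinity is
\[
g(\infty)(\al,\beta)=(X_\infty(\infty),Y_\infty(0)),
\]
which does not depend on $\beta$.
\end{lem}

\begin{proof}
\emph{Step 1. Complex $L$.} For $\re L$ large and $|\im L|<e^{\re L}$, solve the integral equations along the path $[0,\re L]\cup[\re L,L]$. On it the operator exponentials have norm at most one, and $\int|e^{-2s}||ds|\le2$. So the contraction principle still applies, and $g(L)$ is uniformly bounded.

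To see that $g$ is holomorphic, assume first that $\sA$ and $\sbb$ are bounded. For $L'$ near $L$, prolong the path by the segment $[L,L']$. The fixed point on the prolonged path is holomorphic in $(L',\al,\beta)$. It solves a holomorphic ordinary differential equation, so it continues to a neighborhood of the path. By uniqueness it gives the value $g(L')$.

In general, replace $\sA,\sbb$ by $\min(\sA,j),\min(\sbb,j)$. As $j\to\infty$ the exponentials converge strongly, uniformly along the path, and so the fixed points converge. A bounded pointwise limit of holomorphic maps is holomorphic.

\emph{Step 2. Differences.} Let $(\sT g)(L)=g(L+2\pi i)-g(L)$. We claim that for every $N$
\be\label{diff}
\|\sT^Ng(L)\|\le C_Ne^{-2N\re L}\qquad\text{in }\Sigma(L_0),\text{ for large }\re L.
\ee
Prolong the path from $L$ to $L+2\pi iN$, and impose the value $\beta$ at the new endpoint. On the $l$-th added segment of length $2\pi$, multiply $F$ by a complex number $z_l$. The contraction principle applies for $|z_l|\le e^{2\re L}/(2\pi N)$. The output $\Gamma(z_1,\dots,z_N)\in\mathcal X$ is bounded and holomorphic there.

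The spectra consist of integers. So a segment with $z_l=0$ acts as the identity, and it can be deleted because $e^{-s}$ is $2\pi i$-periodic. On a vertical line the initial value problem has unique solutions in both directions, so a retraced piece of the path can be deleted too. Hence $\Gamma(z)=g(L+2\pi i\sum z_l)$ for $z\in\{0,1\}^N$. Therefore
\[
\sT^Ng(L)=\int_{[0,1]^N}\pa_{z_1}\cdots\pa_{z_N}\Gamma\,dz,
\]
and Cauchy's estimates give \eqref{diff}.

\emph{Step 3. The expansion.} Say that $h$ has order $\tau$ if
\[
h=\sum_{0\le j<\tau}P_j(L)e^{-jL}+O(e^{-\tau\re L})\qquad\text{in }\Sigma(L_0),
\]
with polynomials $P_j$. We claim that if $h$ is bounded and holomorphic, and $\sT h$ has order $\tau\notin\mathbb Z$, then $h$ has every order less than $\tau$. This is the Cauchy-Heine argument from asymptotic analysis.

Subtract $\sum\tilde P_je^{-jL}$, where $\sT\tilde P_j=P_j$. We may then assume that $\sT h=O(e^{-\tau\re L})$ and that $h$ grows polynomially. On a strip $y_0<\im L<y_0+2\pi$, regard $h$ as a function of $z=e^{-L}$ in a slit disc. It has at most logarithmic growth at $0$, and its jump across the slit is $O(|z|^\tau)$. By Cauchy's formula it is the sum of a function holomorphic at $0$ and the Cauchy integral of the jump. In that integral write
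\[
\frac1{z'-z}=\sum_{j<\tau}\frac{z^j}{z'^{\,j+1}}+\frac{(z/z')^{\lceil\tau\rceil}}{z'-z}.
\]
This gives $h=\sum_{j<\tau}h_jz^j+O(|z|^\tau)$ with constants $h_j$, at angular distance at least $\pi/4$ from the slit. The choices $y_0=\pm\pi/2$ cover $0\le\im L\le2\pi$, and they give the same $h_j$ since the two regions overlap. Any point of $\Sigma(L_0)$ is reached from this strip by $O(|L|)$ shifts by $\pm2\pi i$, and each costs $O(e^{-\tau\re L})$. The claim follows.

Applying the claim $N$ times to \eqref{diff}, we see that $g$ has every order less than $2N$. The polynomial $P_0$ is constant because $g$ is bounded. Thus $g\in\sD(\mathcal X)$.

Finally, for real $L$, the pair $(X_\infty,Y_\infty+e^{-(L-s)\sbb}\beta)$ solves the integral equations up to an error $O(e^{-L})$. This identifies $g(\infty)$.
\end{proof}

\subsection{The reduced energy}

Fix a nonzero radial function $0\le\chi\in C_c^\infty(B_1)$, and take $\chi_l=\chi Z_l$ in Lemma \ref{linear}. The operator in \eqref{inv} is Fredholm of index zero, so it is invertible with uniform bounds. For separated $\theta$ with small $\va$, the implicit function theorem therefore gives a unique pair $(\tilde V_\theta,c)$, with $\tilde V_\theta\in H_0^1(\om)$ close to $V_\theta$ in $L^{p+1}$, such that
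\be\label{LS}
J'(\tilde V_\theta)=\sum c_{il}\chi_{il},\qquad\int(\tilde V_\theta-U_i)\chi_{il}=0 .
\ee
It is $C^1$ in $\theta$. Put $f(\theta)=J(\tilde V_\theta)-kJ_0$. Differentiating the constraints gives $\int\chi_{jl'}\pa_{il}\tilde V_\theta=O(1)$, and hence
\be\label{gradf}
|\pa_{il}f|\le C|c| .
\ee

\begin{prop}\label{fdulac}
Let $a^0\in\om^{(k)}$ and $b^0\in(0,\infty)^k$. There is $c_0>0$ such that, in the variables
\[
\lda_i^{-1}=c_0b_ie^{-L},\qquad\sx=(a-a^0,b-b^0),
\]
$f$ is the restriction of an element of $\sD(\cO_{\mathbf r})$, for some $\mathbf r$, and $f(\infty)=0$.
\end{prop}

\begin{proof}
Let $R$ be large, $r$ small, and $c_0=r/R$. Divide $\om$ into the cores $\{|x-a_i|<R/\lda_i\}$, the necks $\{R/\lda_i\le|x-a_i|\le rb_i\}$, and the remaining exterior $\om_\sx$. We construct a solution $u$ of \eqref{LS} piece by piece.

\emph{Step 1. Necks.} Write $x=a_i+R\lda_i^{-1}e^s\omega$, with $0\le s\le L$ and $|\omega|=1$, and
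\[
u=c_n\xi_i|x-a_i|^{2-n}W(s,\omega).
\]
Let $\sA$ multiply spherical harmonics of degree $j$ by $j$, and let $\sbb=\sA+n-2$. The equation $-\Delta u=u^p$ becomes
\[
(\pa_s+\sA)(\pa_s-\sbb)W=-n(n-2)R^{-2}e^{-2s}W^p .
\]
Encode the Cauchy data by $W=1+X+Y$ and $\pa_sW=-\sA X+\sbb Y$, with $X,Y$ in the Banach algebra $\mathcal H=H^{n+7/2}(\mathbb S^{n-1})$. We obtain \eqref{neck} with
\[
F_1=-F_2=n(n-2)R^{-2}(\sA+\sbb)^{-1}(1+X+Y)^p .
\]
Adjoin to $X$ a scalar component $I$, on which $\sA$ acts as zero, with $I(0)=0$ and $I'=R^{-n}e^{-ns}\int W^{p+1}d\omega$. The integral of $u^{p+1}$ over the neck is then $c_n^{p+1}I(L)$.

For small $r_0$ and large $R$, Lemma \ref{necklem} applies. It gives $g=(g^X,g^Y,g^I)\in\sD(\mathcal X)$, whose components are the values $X(L)$, $Y(0)$ and $I(L)$.

\emph{Step 2. Cores and exterior.} In a core write $u=\lda_i^{\frac{n-2}2}u_i(\lda_i(x-a_i))$, with $u_i$ near $U$ in $H^{n+4}(B_R)$. Let $(X_i^c,Y_i^c)$ be the Cauchy data of $W=|y|^{n-2}u_i/c_n$ on $\pa B_R$. For $u_i=U$ they are $O(R^{-2})$.

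In the exterior write $z=e^{-L}$ and $u=(c_0z)^{\frac{n-2}2}u_0$, so that $-\Delta u_0=c_0^2z^2u_0^p$ and $u_0=0$ on $\pa\om$. Pull back to $\om_0$ by diffeomorphisms which are affine in $\sx$, equal to the identity near $\pa\om$, and similarities near the inner spheres. The coefficients of the equation are then holomorphic in $\sx$. Let
\[
\cG=c_n\sum_j(b_j^0)^{\frac{n-2}2}G(a_j^0,\cdot).
\]
By Hopf's lemma, $u_0\mapsto u_0^p=\cG^p(u_0/\cG)^p\in C^{1/2}$ is holomorphic near $\cG$, among the $C^{2,1/2}(\overline{\om_0})$ functions vanishing on $\pa\om$. So for $(z,\sx)$ small, and Dirichlet data $\varphi\in\mathcal H^k$ on the inner spheres near those of $\cG$, there is a solution $u_0$ which is holomorphic in $(z,\sx,\varphi)$.

By boundary regularity at the inner spheres, its Cauchy data $(X_i^e,Y_i^e)$ are locally bounded in $\mathcal H^2$, and hence holomorphic with values there. For $u_0=\cG$ we have $X_i^e=0$ and $Y_i^e=O(r^{n-2})$.

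\emph{Step 3. Matching.} Consider the system
\begin{gather}
-\Delta u_i-u_i^p=\sum_lc_{il}\chi_l,\qquad\int(u_i-U)\chi_l=0,\qquad Y_i^c=g^Y(X_i^c,Y_i^e),\label{m1}\\
X_i^e=g^X(X_i^c,Y_i^e).\label{m2}
\end{gather}
It is holomorphic in the unknowns $(u_i,c,\varphi)$ and in the parameters $(g,z,\sx)\in\mathcal X\times\C\times\C^{k(n+1)}$. At $(g(\infty),0,0)$ it is solved by $u_i=U$, $c=0$, $u_0=\cG$. Indeed, $W=(1+R^{-2}e^{-2s})^{-\frac{n-2}2}$ solves the neck equation on $[0,\infty)$ and tends to $1$. Since $g(\infty)$ does not depend on its second argument, the linearization at this solution is triangular. We check that the diagonal blocks are invertible.

The map $\dot u\mapsto(\Delta\dot u,\dot Y^c)$ is an isomorphism from $H^{n+4}(B_R)$ onto $H^{n+2}(B_R)\times\mathcal H$. This is because $\dot Y^c$ is a multiple of the trace when $\dot u$ is harmonic. The derivative of $g^Y(\infty)$ is compact, owing to the factor $(\sA+\sbb)^{-1}$. So the block \eqref{m1} is Fredholm of index zero. An element of its kernel is continued, by the linearized neck solution on $[0,\infty)$, to a solution of
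\[
-\Delta\dot u-pU^{p-1}\dot u=\sum_l\dot c_l\chi_l\ \text{ in }\R^n,\qquad\dot u=O(|y|^{2-n}),\qquad\int\dot u\chi_l=0.
\]
As in Lemma \ref{linear}, $\dot c=0$ and $\dot u=0$.

The block \eqref{m2} acts on harmonic functions in $\om_0$ that vanish on $\pa\om$. Up to constant factors, it takes the traces of their singular parts at the inner spheres, that is, of the parts which extend harmonically outwards and decay at infinity. If these vanish, the function is harmonic in $\om$ and so is zero. Given singular parts are attained by summing them and subtracting the harmonic function in $\om$ with the same values on $\pa\om$. So this block is invertible too.

\emph{Step 4. Conclusion.} The implicit function theorem gives a solution which is holomorphic in $(g,z,\sx)$. Substitute $g=g(L)$ and $z=e^{-L}$. For real $(L,\sx)$ the pieces are real and positive, and their Cauchy data match. They form a solution $u\in H_0^1(\om)$ of \eqref{LS}.

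As $L\to\infty$, we have $u_i\to U$ and $c\to0$, since \eqref{m1} decouples at $g(\infty)$. The neck solutions are bounded and converge to that of $U$ on compact $s$-intervals, and $u_0$ stays bounded. So $\|u-V_\theta\|_{p+1}\to0$, and $u=\tilde V_\theta$ by uniqueness. Testing \eqref{LS} with $u$ gives
\[
J(u)=\frac1n\sum_i\Big(\int_{B_R}u_i^{p+1}+c_n^{p+1}g^I(X_i^c,Y_i^e)\Big)+\frac{(c_0z)^n}n\int_{\om_\sx}u_0^{p+1}+\frac12\sum c_{il}\int\chi_lU .
\]
The right side is a holomorphic function of $(g,z)$ with values in some $\cO_{\mathbf r}$. It tends to $kJ_0$ as $L\to\infty$. Now apply (D1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{loj}]
By the implicit function theorem, we may move $\theta$ a distance $O(\eta)$ so that $\int(u-U_i)\chi_{il}=0$ for all $i,l$. Let $\tilde w=u-\tilde V_\theta$. Then $\int\chi_{il}\tilde w=0$, and $J'(u)-\sum c_{il}\chi_{il}-J''(V)\tilde w$ is small compared with $\|\tilde w\|$. So \eqref{inv} gives $\|\tilde w\|+|c|\le C\|J'(u)\|_*$. Since $\langle J'(\tilde V_\theta),\tilde w\rangle=0$, we get
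\[
|\E-f(\theta)|\le C\|J'(u)\|_*^2 .
\]
If the right side is at least $\E/2$, both conclusions hold for $\vartheta<\frac12$ and $\phi(s)\ge Cs^{-1/2}$. Otherwise $\E/2\le f\le2\E$.

The points $(a,b)$ with $b_i=(\va\lda_i)^{-1}$ lie in a compact set. Cover it by finitely many neighborhoods in which Propositions \ref{fdulac} and \ref{finite} apply, with $c_0e^{-L}=\va$. By \eqref{gradf},
\[
|\nabla_\sx f|+e^L|\pa_Lf|\le C\va^{-1}\|J'(u)\|_* .
\]
So \eqref{L2} gives the first conclusion, with $C\phi(s/2)$ in place of $\phi(s)$. If $\E\le\va^N$ with $N$ large, then \eqref{L1} gives $\|J'(u)\|_*\ge c\va\E^{1-\vartheta}\ge\E^{1-\vartheta/2}$.
\end{proof}

\begin{cor}\label{centers}
In Proposition \ref{global}, $a(t)$ converges to some $a^\infty\in\om^{(k)}$, and $\va(t)\le Ct^{-\gamma}$ for some $\gamma>0$.
\end{cor}

\begin{proof}
By \eqref{west}, \eqref{basic} and Theorem \ref{loj},
\[
|\dot a|\le C\va D\le C\phi(\E)D^2=-Cp\,\phi(\E)\dot\E,
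\]
which is integrable. So $a(t)$ converges, and the limit lies in $\om^{(k)}$ by separation.

Suppose that $\E(t_1)\le(\va(t_1)/2)^N$ at a large time $t_1$. As long as $\va\ge\va(t_1)/2$, we have $\E\le\va^N$, and so $D\le C\E^{\vartheta-1}D^2=-C'\ddt\E^\vartheta$. During this time $\ln\va$ varies by at most $C\E(t_1)^\vartheta<\ln2$. Thus $\va$ never reaches $\va(t_1)/2$, which contradicts $\va\to0$. Hence $\va\le2\E^{1/N}$ for large $t$.

Finally, $D\ge c\va/\phi(\E)\ge c\va\E\ge c\E^2$ by Lemma \ref{Dsmall}. So $\dot\E\le-c\E^4$ and $\E\le Ct^{-1/3}$.
\end{proof}

\section{Multi-bubble dynamics}\label{s6}

Consider any solution of \eqref{flow} having a decomposition with separated parameters. Write $\mu=\mu(a(t))$, and define
\[
h=\sum_i\frac{\zeta_i(a)}{\xi_i},\qquad\ba=(k/h)^{\frac2{n-2}},\qquad z=\frac\mu\ba,\qquad\cN=h^2\,\xi\cdot M\xi .
\]
Then $\ba$ is comparable to $\va$. By \eqref{ode}, $|\dot a|\le C\va^n+C\va\er\le C\er$. Since $\zeta\cdot M\xi=\mu\,\zeta\cdot\xi$, we obtain
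\be\label{h}
\frac{\dot h}h=A\mu\frac{\zeta\cdot\xi}h+O(\er).
\ee
Given $a^0$ with $\mu(a^0)=0$, put $\zeta^0=\zeta(a^0)$ and
\[
\mathbf v_i=\frac{2A}{(n-2)^2}(\zeta^0_i)^{\frac4{n-2}}\nabla_{a_i}\mu(a^0),\quad B_1=\frac{2A}{(n-2)k},\quad B_2=\sum_i\mathbf v_i\cdot\nabla_{a_i}\mu(a^0),\quad z_*=\sqrt{B_2/B_1}.
\]

\begin{lem}\label{degen}
If $a$ is near $a^0$, then
\be\label{N}
\dot\cN\le\va^{n-2}(-c\cN+C|\mu|+C\va)+CD^2,\qquad\Big|\frac\xi{|\xi|}-\zeta(a)\Big|^2\le C(\cN+C|\mu|).
\ee
If $|a-a^0|+|\xi/|\xi|-\zeta^0|+\va^{1/2}\le\eta$ with $\eta$ small, then
\begin{align}
\dot\ba/\ba&=-\ba^{\,n-1}\big(B_1z+O(\eta)(1+|z|)\big)+O(D^2/\eta),\label{eps}\\
\dot a_i/\ba&=-\ba^{\,n-1}\big(\mathbf v_i+O(\eta)\big)+O(D^2/\eta),\label{a}\\
\dot z&=\ba^{\,n-1}\big(B_1z^2-B_2+O(\eta)(1+z^2)\big)+O\big((1+|z|)D^2/\eta\big).\label{z}
\end{align}
\end{lem}

\begin{proof}
Let $P$ be the squared length of the component of $\xi/|\xi|$ orthogonal to $\zeta(a)$. Near $a^0$ the eigenvalues of $M$ other than $\mu$ are bounded below by a positive constant. Hence
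\[
cP-C|\mu|\le\cN\le CP+C|\mu|,\qquad\sigma^2\ge cP,\qquad|\xi/|\xi|-\zeta(a)|^2\le2P .
\]
By \eqref{ode}, $\ddt(\xi\cdot M\xi)=-2A\sum\xi_i^2(M\xi)_i^2+O(|\xi|^2\er)$. Together with \eqref{h}, this gives \eqref{N}.

Under the second hypothesis, $\sigma\le C\eta$, and so $\er\le C(\eta\va^{n-1}+D^2/\eta)$. Also $\xi=\ba^{\frac{n-2}2}(\zeta^0+O(\eta))$ and $\nabla\mu=\zeta\cdot(\nabla M)\zeta$. So \eqref{h} gives \eqref{eps}, and \eqref{ode} gives \eqref{a}. The two together give \eqref{z}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rates}]
Assume that (i) fails. Propositions \ref{global} and \ref{relative} and Corollary \ref{centers} give the relative error estimate, the lower bound for $\lda_i$, and the limit $a^\infty$. In particular $v$ is unbounded, so the two alternatives exclude each other. The quotient $Y_\om(v(t))$ is nonincreasing and tends to $k^{2/n}K(n)$. It can be constant only if $v$ is a multiple of a fixed function \cite[Lemma 3.1]{JX24}, which is not the case. Hence $k^{2/n}K(n)<Y_\om(\rho_0^m)$.

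We have $\er\le C\va^{n-1}$ and $h\to\infty$. If $\mu(a^\infty)<0$, then \eqref{h} would make $h$ eventually decreasing. So $\mu(a^\infty)\ge0$. The convergence of $\lda_i/\lda_j$ is obtained in each of the two cases below.

\emph{Case 1: $\mu(a^\infty)>0$.} By \eqref{h}, $\ddt h^2$ eventually lies between two positive constants. So each $\xi_i$ is comparable to $t^{-1/2}$. Then $|\dot a|\le C\va^n\le Ct^{-\frac n{n-2}}$, which gives the estimate for $a$.

The vector $b(t)=\sqrt{2At}\,\xi(t)$ stays in a compact subset of $(0,\infty)^k$. With $M=M(a^\infty)$, it satisfies
\[
t\dot b_i/b_i=\tfrac12\big(1-b_i(Mb)_i\big)+o(1).
\]
The function $\Phi(b)=\frac12b\cdot Mb-\sum\ln b_i$ is strictly convex and proper on $(0,\infty)^k$, and
\[
t\ddt\Phi(b)=-\frac12\sum_i\big(1-b_i(Mb)_i\big)^2+o(1).
\]
Hence $b(t)$ converges to the unique critical point of $\Phi$. This proves (a).

\emph{Case 2: $\mu(a^\infty)=0$.} Take $a^0=a^\infty$. Since $h\to\infty$ and $|\dot h/h|\le C\va^{n-2}$, we have $\int^\infty\va^{n-2}=\infty$. By \eqref{N} and Lemma \ref{Dsmall}, $\dot\cN\le\va^{n-2}(-c\cN+o(1))$. So $\limsup\cN\le0$ and $\xi/|\xi|\to\zeta^0$. Therefore $\sigma\to0$ and $D^2=o(\va^{n-1})$.

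Thus \eqref{eps}--\eqref{z} hold with $o(1)$ in place of $O(\eta)$, and without the terms in $D^2$. In particular $\dot\mu=-\ba^{\,n}(B_2+o(1))$.

We claim that $\limsup z\le z_*$. Otherwise, by \eqref{z}, $z\ge z_*+c$ for all large $t$. Then $\dot\ba=-B_1z\ba^{\,n}(1+o(1))<0$, and $-\dot\mu\le(z_*+o(1))(-\dot\ba)$. Both $\mu$ and $\ba$ tend to zero. Integrating from $t$ to $\infty$ gives $z\le z_*+o(1)$, a contradiction.

If $\nabla\mu(a^\infty)=0$, then $z_*=0$. By \eqref{eps}, $\ddt\ba^{\,1-n}\le o(1)$. This proves (c).

If $\nabla\mu(a^\infty)\ne0$, then $\mu$ eventually decreases to zero, so $z$ is positive and bounded. By \eqref{eps}, $\int^\infty\ba^{\,n-1}=\infty$. If $\liminf z<z_*$, then \eqref{z} gives $\dot z\le-c\ba^{\,n-1}$ from some time on, and $z$ would become negative. So $z\to z_*$, and
\[
\ddt\ba^{\,1-n}\to(n-1)B_1z_*=B .
\]
Since $\lda_i^{-1}=\ba\,((\zeta_i^0)^{\frac2{n-2}}+o(1))$, this and \eqref{a} prove (b).

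\emph{Star-shaped domains.} Let $\om$ be star-shaped about $0$, with outer normal $\mathbf n$. Pohozaev's identity excludes (i). Suppose that $\mu(a)=0$ and $\nabla\mu(a)=0$, and let $\cG=\sum\zeta_jG(a_j,\cdot)$. By the formulas for $g_i$ in Lemma \ref{expand}, $\cG=\zeta_i|x-a_i|^{2-n}+O(|x-a_i|^2)$ near $a_i$, with a harmonic remainder. So the divergence free field
\[
\Big(x\cdot\nabla\cG+\frac{n-2}2\cG\Big)\nabla\cG-\frac12|\nabla\cG|^2x
\]
has zero flux through small spheres around each $a_i$. Hence $\int_{\pa\om}|\nabla\cG|^2\,x\cdot\mathbf n=0$. This contradicts Hopf's lemma, and so (c) does not occur.
\end{proof}

\section{Solutions with the slower rate}\label{s7}

\begin{lem}\label{zero}
For every $k\ge2$ there is $a^0\in\om^{(k)}$ with $\mu(a^0)=0$ and $\nabla\mu(a^0)\ne0$.
\end{lem}

\begin{proof}
Consider first the half-space $\{x^n>0\}$. Take the points $(sx_i',1)$, $s>0$, with distinct $x_i'\in\R^{n-1}$. Then $M_{ii}=2^{2-n}$ and
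\[
M_{ij}=(r^2+4)^{\frac{2-n}2}-r^{2-n},\qquad r=s|x_i'-x_j'| .
\]
These entries have positive derivative in $s$. Since $\zeta$ has positive entries, $\pa_s\mu>0$. As $\mu$ runs from $-\infty$ to $2^{2-n}$, it has a simple zero.

Under dilation about a boundary point, $\om$ converges to a half-space and $H$ converges locally smoothly. So the simple zero persists for a large dilate of $\om$. A dilation only multiplies $M$ by a constant, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Fix $a^0$ as in Lemma \ref{zero}, so that $z_*>0$. Fix small numbers $\eta_1\ll\eta$. Below, $o(1)$ refers to a parameter $\va_0\to0$, and constants may depend on $\eta$.

\emph{Step 1. A shooting problem.} Let $\mathcal W$ be the set of nonnegative functions having a decomposition with
\[
|a-a^0|+|\xi/|\xi|-\zeta^0|<\eta/2,\qquad\va<\sqrt{\va_0},\qquad\|w\|_{p+1}<\eta .
\]
It is relatively open in the nonnegative cone of $L^{p+1}$. On it we define the continuous map
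\[
\mathcal F(u)=\Big(\int(u^p-V^p)PU_1,\dots,\int(u^p-V^p)PU_k,\ \mu(a)\Big)\in\R^{k+1}.
\]
Let $\Pi=\{(\al,s)\in\R^k\times\R:|\al_i-1|<\eta_1,\ |s|<\eta_1\}$, and consider the initial data
\[
u_{\al,s}=\sum_i\al_iPU_{a_i^0+s\nabla_{a_i}\mu(a^0),\,\lda_i^0},\qquad\lda_i^0=\va_0^{-1}(\zeta_i^0)^{-\frac2{n-2}}.
\]
Let $v_{\al,s}$ be the corresponding solution of \eqref{flow}. It is obtained by solving \eqref{fde} with $\rho_0=u_{\al,s}^p$ and using $\frac{n+2}4$ in place of $T^*$ in \eqref{resc}. By $L^1$ contraction and comparison \cite{Va}, $v_{\al,s}(t)\in L^{p+1}$ is continuous in $(t,\al,s)$. It is classical for $t>0$ as long as it is nonzero, and the energy inequality holds from $t=0$.

Since $\int U^pZ_l=0$, the parameters in the decomposition of $u_{\al,s}$ are within $o(1)$ of those in its definition. Hence, uniformly on $\overline\Pi$,
\[
\mathcal F(u_{\al,s})=\Big(nJ_0(\al_1^p-1),\dots,nJ_0(\al_k^p-1),\ \mu(a^0+s\nabla\mu(a^0))\Big)+o(1).
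\]
This map has Brouwer degree one on $\Pi$.

\emph{Step 2. A priori estimates.} Suppose that $v=v_{\al,s}$ stays in $\mathcal W$ on $[0,T]$ and that $\mathcal F(v(T))=0$. We claim that, uniformly in $T$ and on $[0,T]$,
\be\label{apriori}
\begin{gathered}
|z|\le2z_*,\qquad\ba(t)\le C(\va_0^{1-n}+t)^{-\frac1{n-1}},\\
|\al-1|+|s|+|a-a^0|+|\xi/|\xi|-\zeta^0|+\|w\|_{p+1}=o(1).
\end{gathered}
\ee

By \eqref{orth}, \eqref{coer} and $\mathcal F(v(T))=0$, we have $J(v(T))\ge kJ_0+c\|w(T)\|^2-o(1)$. A direct computation gives $J(u_{\al,s})\le kJ_0-c|\al-1|^2+o(1)$. Therefore
\[
|\al-1|^2+\|w(T)\|^2+\int_0^TD^2=o(1).
\]
Each $t\in[0,T]$ is within distance one of a time $t'$ with $t'=T$ or $D(t')=o(1)$. In both cases $\|w(t')\|=o(1)$. By \eqref{basic} and $|\dot\theta|\le CD$, it follows that $\|w(t)\|_{p+1}=o(1)$.

By \eqref{z}, $\dot z\ge-CD^2$ when $\frac32z_*\le z\le2z_*$, and $\dot z\le CD^2$ when $|z|\le\frac12z_*$. Since $z(T)=0$, we must have $-o(1)\le z\le2z_*$ on $[0,T]$. In this range \eqref{eps} and \eqref{z} give
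\[
\ddt\Big(\ln\ba+\frac z{2z_*}\Big)\le\ba^{\,n-1}\Big(B_1z\Big(\frac z{2z_*}-1\Big)-\frac{B_2}{2z_*}+O(\eta)\Big)+CD^2\le-c\ba^{\,n-1}+CD^2 .
\]
So $y=\ba\exp(\frac z{2z_*}-C\int_0^tD^2)$, which is comparable to $\ba$, satisfies $\dot y\le-cy^n$. This gives the bound for $\ba$, and also $\int_0^T\ba^{\,n}\le C\va_0$.

By \eqref{a}, $|a(t)-a(0)|\le C\va_0$. Since $|\mu(a(0))|\le2z_*\ba(0)$, we get $s=o(1)$, and then $a-a^0=o(1)$. Finally $\cN(0)=o(1)$, so \eqref{N} gives $\xi/|\xi|-\zeta^0=o(1)$. This proves \eqref{apriori}.

\emph{Step 3. Conclusion.} Fix $\va_0$ small. The set of $(T,\al,s)\in[0,\infty)\times\Pi$ for which $v_{\al,s}$ stays in $\mathcal W$ on $[0,T]$ is relatively open. By \eqref{apriori}, the zeros of $\mathcal F(v_{\al,s}(T))$ with $T\le T_1$ form a compact subset of it, for every $T_1$. The homotopy invariance of the degree therefore gives a zero $(\al_T,s_T)$ for every $T$.

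Let $(\al,s)$ be a limit point of these zeros as $T\to\infty$. By continuity, $v_{\al,s}$ satisfies \eqref{apriori} for all $t\ge0$. Its $L^{p+1}$ norm stays between positive constants. So the solution of \eqref{fde} with $\rho_0=u_{\al,s}^p$ has extinction time $\frac{n+2}4$, and $v_{\al,s}$ is its rescaling \eqref{resc}.

As $\ba\to0$, alternative (ii) holds with $k$ bubbles. The bound on $z$ gives $\mu(a^\infty)=0$. Since $a^\infty$ is close to $a^0$, we have $\nabla\mu(a^\infty)\ne0$. So this solution satisfies (b). Finally, $Y_\om(u_{\al,s})=k^{2/n}K(n)+o(1)$.
\end{proof}

\end{document}
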